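# The bit-probe complexity of dynamic partial sums is Θ(log n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that maintaining an array of n bits under updates and prefix-parity queries requires Ω(log n) bit probes per operation, matching the classical tree. The best previous lower bound was Ω(log n / log log log n), due to Pătraşcu and Tarniţă. More generally, we prove the optimal trade-off t_q · log(2 + t_u/t_q) = Ω(log n). It holds with adaptivity, amortization, unbounded space and any constant error below 1/2. It holds even if updates read memory for free and pay only for the bits they change. The proof resembles the accounting behind Yi's dynamic indexability bound for indivisible records, but applies to arbitrarily encoded memory.

## 1. The problem and the results

Logarithms are base 2. The *partial-sums problem over* $\mathbb Z_m$, for $m\ge2$, is to maintain an initially zero array $A[0..n-1]$ under two operations:

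- update$(i,y)$ sets $A[i]\leftarrow y$;
- sum$(x)$ returns $\sum_{i\le x}A[i]\bmod m$.

The case $m=2$ is *prefix parity*.

We use the standard cell-probe model. Memory consists of $w$-bit cells, and an operation pays for each cell it reads or writes. Computation is free, but an operation's internal state is lost when it ends. The *bit-probe model* is the case $w=1$. We allow unlimited memory, a free shared random string, and fresh coins in each operation.

A structure has *amortized times* $t_u,t_q\ge1$ if every fixed sequence of $N_u$ updates and $N_q$ queries has expected cost at most $N_ut_u+N_qt_q$. It has *advantage* $\gamma>0$ if each query in such a sequence is correct with probability at least $1/2+\gamma$.

### Previous results

A balanced tree, or a Fenwick tree [3], solves prefix parity with $O(\log n)$ bit probes per operation. The bit-probe lower bounds on $\max(t_u,t_q)$ are as follows.

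| Source | Lower bound |
|---|---|
| Fredman 1982 [5]; see also Fredman–Saks [6] | $\Omega(\log n/\log\log n)$ |
| Pătraşcu–Tarniţă 2007 [9] | $\Omega(\log n/\log\log\log n)$ |
| **This paper** | $\Omega(\log n)$ |

To my knowledge, the bound of [9] had not been improved.

Logarithmic bounds were known in other settings. Fredman [5] proved one for oblivious algebraic algorithms. Pătraşcu and Demaine [8] proved one when cells and array entries both have $\Theta(\log n)$ bits. Their result is sometimes quoted for one-bit cells, for example in [1, §1.3]. However, their theorems assume $w=\Omega(\log n)$, so that a cell can hold an address, and for prefix parity they give $\Omega(\log n/\log\log n)$. Ko's recent higher bounds for Boolean problems [7] concern different, harder problems.

### New results

**Theorem 1.** Fix $\gamma>0$. Every bit-probe structure for partial sums over $\mathbb Z_m$ with advantage $\gamma$ and amortized times $t_u,t_q$ satisfies
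$$t_q\log\Bigl(2+\frac{t_u}{t_q}\Bigr)=\Omega(\log n).$$
In particular, $t_u+t_q=\Omega(\log n)$. This remains true if updates are charged only for the bits they change. The implied constant depends only on $\gamma$.

**Corollary 2.** For fixed $m$, partial sums over $\mathbb Z_m$ has bit-probe complexity $\Theta(\log n)$. Moreover, there is a constant $C$ such that, for every update time $C\log n\le t_u\le n$, the optimal query time is
$$\Theta\Bigl(\frac{\log n}{\log(2+t_u/\log n)}\Bigr).$$

Section 5 gives tight bounds for dynamic prefix problems in monoids and word problems in groups. Section 6 shows that $O(\log n/\log\log\log n)$ probes suffice if the data structure knows the schedule of operations and the current time. Thus no argument that grants this knowledge can beat the previous record.

Theorem 1 gives only $t_q=\Omega(\log n)$ when $t_u=o(\log n)$. We do not determine the exact trade-off in that regime.

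### The idea

Yi [11] views a dynamic index as a sequence of snapshots and charges it only for differences between consecutive snapshots. His ball-shuffling argument applies one dichotomy at every time scale. A batch of records is either rewritten, which the updates pay for, or partly left alone, in which case it occupies one of the few blocks a query may read.

Our proof has a similar dichotomy for memory cells. Split a time interval into β parts, and call a cell *busy* if it changes in most parts of the first half.

1. Updates pay for busy cells, so there are few of them.
2. A changed cell that is not busy is left alone in many parts. A query that reads it during such a part pays for this time scale, and that probe pays for no other scale.
3. A query might evade this charge by reading the cell only during the parts in which it changes. That requires information about the current time. A query reading $q$ bits learns at most $q$ bits about the time, summed over all scales.

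So at a typical scale, a fast query can be answered from old memory and the current contents of a few busy cells. This is impossible, because those cells carry too little information.

Encoding arguments usually have to identify the cells they transmit, which costs more than the one bit each cell holds. Here the busy cells are determined by the past, so identifying them is free.

The tree over time, with each probe charged to one node, comes from Pătraşcu and Demaine [8]. Running queries on outdated memory goes back to Fredman and Saks [6]. Bit reversal is a standard hard instance. Step 3 is an entropy version of the familiar principle that a sequence looks stationary at most scales; see, for example, Drucker [2].

## 2. A theorem about snapshots

Let $n\ge 2$ be a power of two and let $\delta=\log m$. Write $\mathrm{rev}(\tau)$ for the reversal of the $(\log n)$-bit representation of $\tau$.

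Let $X_0,\dots,X_{n-1}$ be independent and uniform in $\mathbb Z_m$. At time $\tau$, entry $\mathrm{rev}(\tau)$ is set to $X_\tau$. The correct answer to query $x$ at time $\tau$ is therefore
$$\sum_{s\le\tau:\ \mathrm{rev}(s)\le x}X_s .$$

A **snapshot scheme** consists of the following.

- A random seed $R$, independent of $X$.
- Memory states $S_{-1},S_0,\dots,S_{n-1}$ with $w$-bit cells, where $S_\tau$ is an arbitrary function of $(R,X_0,\dots,X_\tau)$.
- A decision tree over memory cells, with outputs in $\mathbb Z_m$, for each value of $(R,x,\rho)$. Here $\rho$ denotes the query's own coins. The tree does not depend on $\tau$.

Let $\Delta_\tau$ be the set of cells on which $S_\tau$ and $S_{\tau-1}$ differ.

Put $W=(R,X)$. Let $T$ be a uniform time in $\{0,\dots,n-1\}$, and let $Z=(x,\rho)$ be a query with uniform $x$. The variables $W,T,Z$ are independent. Let $\Pi$ be the set of cells read when the tree for $(R,Z)$ runs on $S_T$. Define
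$$q=\mathbb E|\Pi|,\qquad a=H(\Pi\mid R,Z).$$

The quantity $a$ measures how adaptive the queries are. It always satisfies
$$a\le wq. \tag{1}$$
To see this, assume without loss of generality that no tree reads a cell twice. Given $(R,Z)$, the string of contents read determines $\Pi$ and ranges over a prefix-free set. Its entropy is therefore at most its expected length.

**Theorem 3.** Suppose that a snapshot scheme satisfies the following conditions.

1. At each fixed time $\tau$, its answer is correct with probability at least $1/2+\gamma$ over $W$ and $Z$.
2. $\mathbb E\sum_\tau|\Delta_\tau|\le un$.
3. $q+a\le t$.

Then
$$t\log\Bigl(2+\frac{uw}{t\delta}\Bigr)\ge c_\gamma\log n,$$
where $c_\gamma>0$ depends only on $\gamma$.

We use Pinsker's inequality in the form $\mathrm{TV}\le\sqrt{\mathrm{KL}/2}$, which remains valid when divergence is measured in bits. We also use the following standard estimate.

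**Fact 4.** If $Y$ is uniform in $\mathbb Z_m$, a guess for $Y$ computed from a random variable $G$ is correct with probability at most $1/2+\sqrt{2I(Y;G)/\delta}$.

*Proof.* Suppose the success probability is $p=1/2+\varepsilon$ with $\varepsilon>0$. If $Y$ and $G$ were independent, it would be $1/m$. By data processing, $I(Y;G)$ is at least the binary divergence $d(p\,\|\,1/m)$.

If $\delta\le4$, Pinsker's inequality gives $d\ge2\varepsilon^2\ge\varepsilon^2\delta/2$. If $\delta>4$, then $d\ge p\delta-1\ge\delta/4\ge\varepsilon^2\delta/2$. ∎

## 3. Proof of Theorem 3

Let $\beta$ be a power of two with $4\le\beta\le n$, and put $h=\lfloor\log_\beta n\rfloor$. Build a $\beta$-ary tree of height $h$ over time. Its nodes at depth $j$ are the aligned intervals of length $k_j=n/\beta^j$. Every internal node has length at least $\beta$. Let $V_j$ be the node at depth $j$ that contains $T$.

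For a node $v$, let
$$D(v)=\bigcup_{\tau\in v}\Delta_\tau$$
be the set of cells changed during $v$. If $v$ has children $v_1,\dots,v_\beta$ in time order, its set of **busy cells** is
$$K(v)=\{c:\ c\in D(v_i)\text{ for more than }\beta/4\text{ indices }i\le\beta/2\}.$$
The set $K(v)$ is determined by the snapshots up to the end of the first half of $v$.

For $0\le j<h$, define
$$\kappa_j=\frac{\mathbb E|K(V_j)|}{k_j},$$
and let $B_j$ be the event that $\Pi$ meets $D(V_j)\setminus K(V_j)$.

### 3.1 Updates pay for busy cells

**Lemma 5.** $\displaystyle\sum_{j<h}\kappa_j\le 4u/\beta$.

*Proof.* Fix $W$ and a cell $c$ that belongs to $N_c\ge1$ of the sets $\Delta_\tau$. The nodes $v$ with $c\in D(v)$ form a rooted subtree with at most $N_c$ leaves.

In any rooted tree, the sum of (number of children $-\,1$) over internal nodes equals the number of leaves minus one. A node with $c\in K(v)$ contributes at least $\beta/4$ to this sum. Hence $c$ is busy at no more than $4N_c/\beta$ nodes.

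Summing over cells and taking expectations gives $\mathbb E\sum_v|K(v)|\le4un/\beta$. Each node at depth $j$ equals $V_j$ with probability $k_j/n$, so $\sum_j\kappa_j=\frac1n\mathbb E\sum_v|K(v)|$. ∎

### 3.2 Queries pay for the other changed cells

**Lemma 6.** $\displaystyle\sum_{j<h}\Pr[B_j]\le4q+4\sqrt{ah}$.

*Proof.* Let $C_j$ be the event that $\Pi$ meets $D(V_j)\setminus D(V_{j+1})$. Since $D(V_0)\supseteq\dots\supseteq D(V_h)$, these set differences are disjoint. At most $|\Pi|$ of the events can therefore occur, and
$$\sum_{j<h}\Pr[C_j]\le q. \tag{2}$$

Fix $j$. Draw a fresh uniformly random child $V'$ of $V_j$, and let $C'_j$ be the event that $\Pi$ meets $D(V_j)\setminus D(V')$.

Condition on a value of $(W,Z,T)$ for which $B_j$ occurs. Choose a cell $c\in\Pi\cap D(V_j)$ that is not in $K(V_j)$. At least $\beta/4$ of the first $\beta/2$ children do not change $c$. So $c\notin D(V')$ with probability at least $1/4$, which gives
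$$\Pr[B_j]\le4\Pr[C'_j]. \tag{3}$$

Now compare the laws of
$$(W,Z,V_j,\Pi,V_{j+1})\quad\text{and}\quad(W,Z,V_j,\Pi,V').$$
Given $(W,Z,V_j)$, both $V_{j+1}$ and $V'$ are uniform children of $V_j$, and $V'$ is independent of $\Pi$. The divergence of the first law from the second is therefore exactly
$$I_j=I(\Pi;V_{j+1}\mid W,Z,V_j).$$
The events $C_j$ and $C'_j$ are the same predicate applied to the two tuples. By Pinsker's inequality,
$$\Pr[C'_j]\le\Pr[C_j]+\sqrt{I_j}. \tag{4}$$

The node $V_0$ is constant, and $V_{j+1}$ determines $V_j$. The chain rule gives
$$\sum_{j<h}I_j=I(\Pi;V_h\mid W,Z)\le H(\Pi\mid R,Z)=a.$$
By Cauchy–Schwarz, $\sum_j\sqrt{I_j}\le\sqrt{ah}$. Combining this with (2), (3) and (4) proves the lemma. ∎

### 3.3 Every scale must be paid for

**Lemma 7.** For every $j<h$,
$$\gamma\le\frac4\beta+4\Pr[B_j]+\sqrt{\frac{8w\kappa_j}{\delta}}.$$

*Proof.* Fix a node $v$ at depth $j$ and a time $\tau$ in its last quarter. Put $\ell=k_j/4$. Let $F$ consist of $R$ and all $X_s$ with $s$ outside the third quarter of $v$.

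**A hybrid memory.** Let $S^\circ$ be the snapshot at the end of the first half of $v$. Both $S^\circ$ and $K(v)$ are functions of $F$. Let $M$ list the contents of $S_\tau$ on $K(v)$, in address order. Given $F$, this is a string of exactly $w|K(v)|$ bits, so
$$H(M\mid F)\le w\,\mathbb E|K(v)|. \tag{5}$$

Let $\widehat S$ agree with $S_\tau$ on $K(v)$ and with $S^\circ$ elsewhere. It is a function of $(F,M)$, and it differs from $S_\tau$ only inside $D(v)\setminus K(v)$. If a query's run on $S_\tau$ avoids that set, then its run on $\widehat S$ is identical. (A run on $\widehat S$ that fails to halt is assigned output 0.)

**The hybrid cannot answer well.** The third quarter of $v$ is an aligned dyadic interval of length $\ell$. Bit reversal maps it to an arithmetic progression $p_1<\dots<p_\ell$ with difference $n/\ell$ and $p_1<n/\ell$. Put $b(x)=|\{i:p_i\le x\}|$. For uniform $x$, each value in $\{0,\dots,\ell\}$ is taken by $b(x)$ with probability at most $1/\ell$.

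Let $Y_i$ be the sum of the values written at $p_1,\dots,p_i$, and put $Y_0=0$. Taking prefix sums is a bijection of $\mathbb Z_m^\ell$. Hence $Y=(Y_1,\dots,Y_\ell)$ is uniform and independent of $F$. The correct answer to query $x$ at time $\tau$ is $Y_{b(x)}$ plus a function of $(F,x)$.

Put $J_i=I(Y_i;F,M)$. By independence of the $Y_i$ and by (5),
$$\sum_{i=1}^{\ell}J_i\le I(Y;F,M)=I(Y;M\mid F)\le w\,\mathbb E|K(v)|.$$

Fix a value of $Z$ with $b(x)=i\ge1$. This does not alter the law of $W$. The answer on $\widehat S$ yields a guess for $Y_i$ computed from $(F,M)$, and the guess is correct exactly when the answer is. Apply Fact 4, average over $Z$, and use concavity of the square root. The answer on $\widehat S$ is correct with probability at most
$$\frac12+\frac1\ell+\frac1\ell\sum_{i=1}^{\ell}\sqrt{\frac{2J_i}{\delta}}
\ \le\ \frac12+\frac4\beta+\sqrt{\frac{8w\,\mathbb E|K(v)|}{\delta k_j}}.$$

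**Comparison with the real memory.** The answer on $S_\tau$ is correct with probability at least $1/2+\gamma$. The two answers differ with probability at most $\Pr[B_j\mid T=\tau]$. Therefore
$$\gamma\le\frac4\beta+\Pr[B_j\mid T=\tau]+\sqrt{\frac{8w\,\mathbb E|K(v)|}{\delta k_j}}.$$

Average over all $v$ at depth $j$ and all $\tau$ in the last quarter of $v$. These times form a quarter of all times, so the middle term averages to at most $4\Pr[B_j]$. By concavity, the last term averages to at most $\sqrt{8w\kappa_j/\delta}$. ∎

### 3.4 Choosing the arity

Average Lemma 7 over $j<h$, and apply concavity together with Lemmas 5 and 6. For every power of two $\beta$ with $4\le\beta\le n$, this gives
$$\gamma\le\frac4\beta+\frac{16q}{h}+16\sqrt{\frac ah}+\sqrt{\frac{32uw}{\delta\beta h}}. \tag{6}$$

Put $\lambda=uw/(t\delta)$. Let $\beta$ be the least power of two with $\beta\ge\max(8/\gamma,\,32\lambda)$. Then $\log\beta=O_\gamma(\log(2+\lambda))$, so it suffices to prove $t\log\beta=\Omega_\gamma(\log n)$.

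**Case $\beta\le n$.** Inequality (6) gives
$$\gamma/2\le16\,t/h+17\sqrt{t/h}.$$
Either $t\ge h$, or the right side is at most $33\sqrt{t/h}$. In both cases $t\ge(\gamma/66)^2h$. Since $h\ge\log n/(2\log\beta)$, the claim follows.

**Case $\beta>n$.** It suffices to show $t\ge2\gamma$. Every correct answer includes the summand $X_0$, so it is uniform and independent of $(R,Z,T)$. Whether the tree reads any cell is determined by $(R,Z)$. If it does so with probability $p$, its success probability is at most $p+(1-p)/2$. Hence $t\ge q\ge p\ge2\gamma$.

This proves Theorem 3. ∎

## 4. From snapshots to data structures

**Proof of Theorem 1.** By using only a prefix of the array, we may assume that $n$ is a power of two. Put $s=\lceil t_u/t_q\rceil$. Run $n$ rounds. Round $\tau$ performs update$(\mathrm{rev}(\tau),X_\tau)$, followed by $s$ queries with independent uniform arguments.

The expected total cost is at most
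$$n(t_u+st_q)\le2nst_q.$$
So for some fixed $i\in\{1,\dots,s\}$, the $i$-th query of a round has expected cost at most $2t_q$, averaged over rounds.

Let $S_\tau$ be the memory just before the $i$-th query of round $\tau$, and let $S_{-1}$ be the initial memory. Let $R$ consist of the shared random string, the coins of all these operations, and all their query arguments. Then $S_\tau$ is a function of $(R,X_0,\dots,X_\tau)$.

Given its argument, its coins and the shared string, the query procedure is a decision tree over the memory on which it starts. Any writes it makes can be simulated internally. We have thus obtained a snapshot scheme, and we check the three conditions of Theorem 3.

1. The argument and coins of the actual $i$-th query in round $\tau$ are independent of everything before it. A fresh query $Z$ on $S_\tau$ therefore has the same success probability and expected cost. This gives condition 1, and also $q\le2t_q$.
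2. Every change to memory is charged, whether it is made by an update or a query. So condition 2 holds with $u=2(t_u+t_q)\ge2st_q$.
3. Since $w=1$, inequality (1) gives $a\le q$. So condition 3 holds with $t=4t_q$.

As $\delta\ge1$, Theorem 3 yields
$$4t_q\log\Bigl(2+\frac{t_u+t_q}{2t_q}\Bigr)\ge c_\gamma\log n,$$
which implies the stated trade-off. The inequality $\log(2+y)\le2+y$ then gives $t_u+t_q=\Omega(\log n)$. Reads made by updates were never counted. ∎

**Wider cells.** Suppose queries are non-adaptive, meaning that the cells they read depend only on their argument and randomness. Then $a=0$. For every cell size $w$, the same proof gives
$$t_q\log\Bigl(2+\frac w\delta\cdot\frac{t_u+t_q}{t_q}\Bigr)=\Omega(\log n).$$
Again, updates may be arbitrary and pay only for the cells they change.

**Proof of Corollary 2.** The upper bound is folklore. Store $A$ and build a $\beta$-ary tree over it. At each node, store the sum of the entries below its left siblings. For fixed $m$, a query costs $O(\log_\beta n)$ bit probes and an update costs $O(\beta\log_\beta n)$. Take $\beta=2$ for the first claim, and a suitable $\beta=\Theta(t_u/\log n)$ for the second.

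The first lower bound is part of Theorem 1. The second is immediate if $t_q\ge\log n$. Otherwise write $t_q=(\log n)/y$ with $y>1$. Theorem 1 gives
$$y=O\bigl(\log y+\log(2+t_u/\log n)\bigr),$$
and hence $y=O(\log(2+t_u/\log n))$. ∎

## 5. Dynamic prefix and word problems

Frandsen, Miltersen and Skyum [4] studied the maintenance of a length-$n$ word over a fixed finite monoid, under changes to single letters. In the *prefix problem*, a query asks for the product of a given prefix. In the *word problem*, it asks for the product of the whole word. A balanced tree solves both with $O(\log n)$ bit probes per operation.

Pătraşcu and Tarniţă [9] proved that $O(\log n/\log\log n)$ bit probes suffice for both problems if the monoid is group-free, that is, contains no nontrivial group.

**Corollary 8.** The following hold in the bit-probe model.

1. The prefix problem of a finite monoid has complexity $\Theta(\log n)$ if and only if the monoid contains a nontrivial group.
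2. The word problem of a finite group has complexity $O(1)$ if the group is abelian, and $\Theta(\log n)$ otherwise.

The lower bounds allow amortization and any constant advantage.

*Proof.* (1) The group-free case follows from [9]. Otherwise the monoid contains a copy of $\mathbb Z_m$ for some $m\ge2$. Initialize every letter to the identity of that copy and use only its elements. The prefix problem is then partial sums over $\mathbb Z_m$. The $n$ initializing updates alter the total cost in Section 4 by at most a constant factor.

(2) For an abelian group, store the letters and their product.

Otherwise, choose noncommuting elements $f$ and $g$. Let $m\ge2$ be the least positive integer such that $g^m$ commutes with $f$. The element $g^sfg^{-s}$ then determines $s\bmod m$.

Represent $A\in\{0,\dots,m-1\}^n$ by a word of length $2n$, with $g^{A[i]}$ at position $2i$ and the identity at odd positions. Separately maintain $A$ and $g^\sigma$, where $\sigma=\sum_iA[i]$. This costs $O(1)$ extra probes per update.

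To answer sum$(x)$, place $f$ at position $2x+1$, query the product, and restore the identity. The product is $g^sfg^{\sigma-s}$, where $s=\sum_{i\le x}A[i]$. Multiplying on the right by $g^{-\sigma}$ reveals $s\bmod m$. The reduction uses one product query, so it preserves the advantage, and Theorem 1 applies. ∎

## 6. A known schedule allows a triple-logarithmic saving

Our proof uses two features of the standard model: query positions are not known in advance, and an operation is not told the current time. If both are given away, the logarithmic bound is false. With a fixed schedule of positions, the answers are a fixed linear function of the earlier update values, so the following proposition applies.

**Proposition 9.** Fix any lower-triangular matrix $L\in\mathbb F_2^{n\times n}$. Suppose that step $\tau$ is given $\tau$ and a bit $X_\tau$, and must output $(LX)_\tau$. All $n$ steps can be performed deterministically with $O(n\log n/\log\log\log n)$ bit probes in total.

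*Proof.* Let $g=\lfloor\frac12\log\log n\rfloor$, and assume that $n$ is large enough that $g\ge2$.

We use syndrome coding, as in write-once memories [10]. An *accumulator* consists of $2^g$ bits indexed by $\mathbb F_2^g$, all initially zero. Its value is the sum of the indices of its nonzero bits. Adding any vector takes one bit flip, hence two probes. Reading the value takes $2^g$ probes.

Divide time into blocks of $g$ steps, and give each block an accumulator with one coordinate per step. Build a $g$-ary tree whose leaves are the blocks. Each step stores its own input bit.

When a non-root node spanning $k$ steps ends, read its $k$ inputs. Compute their contribution to all outputs in its later siblings, and add these contributions to the corresponding accumulators. Those siblings span fewer than $gk$ steps, hence fewer than $k$ blocks. The cost is at most $3k$ for the node, and so $O(n)$ per level.

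To produce an output, read the current block's accumulator and the inputs received so far in that block. Each input from an earlier block has contributed to the accumulator exactly once, through a child of the two blocks' lowest common ancestor. The output is therefore correct.

The total cost is $O\bigl(n(\log_g n+2^g)\bigr)=O(n\log n/\log\log\log n)$. ∎
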